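# Global smooth solutions in three-dimensional thermo-visco-elastodynamics of finitely-strained simple materials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study incompressible heat-conducting Kelvin–Voigt materials at finite strains, with inertia, in the Eulerian description on a three-dimensional periodic cell. The viscous stress is frame indifferent and linear in the strain rate, and the model contains no higher gradients. We assume that the thermal diffusivity is constant, that the viscosity eventually grows like the square root of the thermal energy, and that the elastic shear stress and its tangent moduli stay bounded at large strains. For arbitrarily large smooth data, we prove that there is a unique smooth solution for all time, with positive temperature. For general smooth stored energies, a singularity can occur only through unbounded strain. Without elasticity, the theorem gives global regularity for the three-dimensional incompressible Navier–Stokes–Fourier system with viscosity $\nu_0+\nu_1\sqrt\theta$, for every $\nu_1>0$. The proof shows that viscous heating controls the cubic term in the enstrophy balance.

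## 1. Introduction

A basic question of continuum mechanics is whether the equations of motion of a three-dimensional body at large strains have unique solutions for all time, cf. Ball [1, Sect. 3]. With a frame-indifferent viscosity, the question is open already for the Kelvin–Voigt rheology. The heat produced by viscosity is usually regarded as a further obstacle, because the energy balance makes it merely integrable. In this article it is the source of regularity.

For simple materials, that is, materials without higher gradients, global solutions are known near equilibrium [16, 20] or in a measure-valued sense [10]. Recent accounts are given in [17, 24]. In two dimensions, global regularity for large data is known for several viscoelastic models with bounded elastic stress [7, 8, 9]. Large-data theories in three dimensions add higher gradients, either to the stored energy [18] or to the viscous stress.

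Our starting point is Roubíček's article [21]. It constructs weak solutions of the compressible Eulerian thermomechanical system with the viscous hyperstress $\nu_2|\nabla^2v|^{p-2}\nabla^2v$, where $p>3$ in three dimensions. It leaves open the case of simple materials, the strict positivity of temperature and the entropy balance, and it does not address uniqueness.

Once the hyperstress is removed, the system contains the three-dimensional Navier–Stokes nonlinearity. Even for incompressible heat-conducting fluids with temperature-dependent viscosity, the general large-data theory provides only weak solutions [5]. Regular solutions were obtained in [19] when the initial temperature, and hence the viscosity, is sufficiently large.

The closest work is that of Tarfulea [22], who proposed that a viscosity growing with temperature might prevent blow-up. For a model in which the conductivity grows as well, he bounded a temperature-weighted enstrophy. His bound requires the conductivity to dominate the viscosity and, in the incompressible case, an a-priori Muckenhoupt bound on the temperature. Our conductivity law is different, and we need neither hypothesis.

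The main features of the present article are the following.

- We obtain *existence, uniqueness and smoothness for all time* for a class of three-dimensional simple materials with inertia. Neither the data nor the coefficients have to be small or large, and the stored energy need not be convex in any sense.
- The temperature stays positive, and the energy and entropy balances hold as equalities.
- The result includes the *three-dimensional Navier–Stokes–Fourier system* with constant heat capacity and conductivity and with the viscosity law $\sqrt\theta$ of kinetic theory.
- For stored energies with unbounded stress, such as the neo-Hookean energy, neither inertia nor heating can produce a singularity while the strain stays bounded.

To our knowledge, no unconditional large-data regularity theorem was previously available for three-dimensional systems of this kind, even without elasticity. The result does not cover compressible materials or constant viscosity, see Remark 3.5.

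Several ingredients have precedents. The Fisher information of the temperature was introduced into thermoelasticity in [3, 4]. We subtract the instantaneous viscous response to the elastic stress, in the spirit of the effective flux and effective velocity of [11, 12, 13]. We estimate convective time derivatives as in [12], and we conclude with a logarithmic inequality as in [2, 7]. The main new ingredients are a monotonicity identity coupling viscous stress and viscous heating (Remark 2.2) and the functional in Step 5 of the proof, which makes the heating absorb the vortex stretching in spite of the nonlocal pressure.

Section 2 describes the model. Section 3 states and proves the theorem. Section 4 gives examples.

## 2. The thermomechanical system and its balance laws

Let $\Omega$ be a rectangular cell in $\mathbb R^3$ with periodic boundary conditions. The mass density is normalized to one. The unknowns are the velocity $v$, the deformation gradient $F\in{\rm SL}(3)$, the temperature $\theta>0$, and the pressure $\pi$, which has zero mean.

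We write $(\nabla v)_{ij}=\partial_jv_i$ and $e(y)={\rm sym}\nabla y$, and we abbreviate $e=e(v)$. The divergence of a matrix field acts on rows. A dot denotes the convective derivative $\partial_t+v\cdot\nabla$. Since ${\rm div}\,v=0$, scalar, vector and matrix fields $f,y,X$ satisfy

$$
\frac{d}{dt}\int f=\int\dot f,\qquad (\nabla y)^{\boldsymbol\cdot}=\nabla\dot y-\nabla y\,\nabla v,\qquad ({\rm div}X)^{\boldsymbol\cdot}={\rm div}\big(\dot X-X\nabla v^\top\big).\tag{2.1}
$$

Integrals without a specified domain are taken over $\Omega$.

The free energy has an energetic, an entropic and a purely thermal part:

$$
\psi(F,\theta)=\phi_0(F)+\theta\phi_1(F)+\gamma(\theta).
$$

The functions $\phi_0,\phi_1$ are frame indifferent. Up to a pressure, the conservative Cauchy stress is therefore the symmetric tensor

$$
T=T_0(F)+\theta T_1(F),\qquad T_i(F)={\rm dev}\big(\phi_i'(F)F^\top\big).
$$

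The entropy is $\eta=-\phi_1(F)-\gamma'(\theta)$ and the heat capacity is $c(\theta)=-\theta\gamma''(\theta)$. Up to a constant, the internal energy is $\phi_0(F)+U(\theta)$, where

$$
U(\theta)=\int_0^\theta c(\vartheta)\,d\vartheta
$$

is the thermal energy. With the Newtonian viscous stress $\nu(\theta)e$ and Fourier's law, the system reads

$$
\dot v={\rm div}\,\sigma+g,\qquad{\rm div}\,v=0,\qquad\text{where }\ \sigma=\nu(\theta)e+T-\pi\mathbb I,\tag{2.2a}
$$

$$
\dot F=(\nabla v)F,\tag{2.2b}
$$

$$
c(\theta)\dot\theta={\rm div}\big(\kappa(\theta)\nabla\theta\big)+h,\qquad\text{where }\ h=\nu(\theta)|e|^2+\theta T_1(F){:}e.\tag{2.2c}
$$

This is the incompressible counterpart of the system in [21], without the hyperstress.

By (2.2b), $(\phi_i(F))^{\boldsymbol\cdot}=T_i{:}e$. Testing (2.2a) by $v$ and (2.2c) by $1$ gives the *total-energy balance*

$$
\frac d{dt}\int\Big(\frac12|v|^2+\phi_0(F)+U(\theta)\Big)=\int g\cdot v.\tag{2.3}
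$$

Testing (2.2c) by $1/\theta$ gives the *entropy balance*

$$
\frac d{dt}\int\eta=\int\Big(\frac{\nu|e|^2}{\theta}+\frac{\kappa|\nabla\theta|^2}{\theta^2}\Big).\tag{2.4}
$$

**Remark 2.1** (*The square root of the thermal energy*). Suppose that the thermal diffusivity $\chi=\kappa/c$ is constant, and put

$$
s=\sqrt{2U(\theta)},\qquad B=\frac\theta sT_1(F).
$$

Then (2.2c) takes either of the forms

$$
\dot U=\chi\Delta U+h,\qquad\quad \dot s=\chi\Big(\Delta s+\frac{|\nabla s|^2}s\Big)+\frac\nu s|e|^2+B{:}e.\tag{2.5}
$$

From now on we regard $\nu$ and $\theta$ as functions of $s$, with derivatives $\nu_s,\nu_{ss},\theta_s$, and we set $\mu=s\nu_s/\nu$.

**Remark 2.2** (*Joint monotonicity of stress and heating*). Define

$$
\begin{aligned}
Q(X_1,X_2)&=|X_1|^2-(1-\mu)X_1{:}X_2+\frac{1-\mu}2|X_2|^2\\
&=\frac{1+\mu}2|X_1|^2+\frac{1-\mu}2|X_1-X_2|^2.
\end{aligned}\tag{2.6}
$$

Since $(\nu/s)_s=(\mu-1)\nu/s^2$, every matrix field $E$ and every first-order derivative $\partial$ satisfy

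$$
\partial(\nu E){:}\partial E-\frac12\,\partial\Big(\frac\nu s|E|^2\Big)\partial s=\nu\,Q\Big(\partial E,\frac{\partial s}sE\Big).\tag{2.7}
$$

For $|\mu|\le1$, the terms created by differentiating the viscosity and the heat source thus combine into a nonnegative expression. No temperature weight is placed on the momentum equation, so the identity can be used with divergence-free test functions.

## 3. Analytical results: global smooth solutions

We first describe the strategy. If $\nu$ is comparable to $s$, then (2.5) suggests that a strain rate $|e|$ acting for a time $1/|e|$ raises the viscosity to the order of $|e|$. The material should therefore behave like one of Ladyzhenskaya's shear-thickening fluids [15]. To turn this heuristic into estimates, we use the equation for $s$ in four ways:

1. tested by $s$, it gives the energy bound;
2. tested by $\Delta s$, it cancels the derivatives of the viscosity in the enstrophy balance;
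3. tested by a function comparable to the strain rate plus $s^2$, it controls the cubic terms;
4. differentiated along the flow and tested by $\dot s$, it gives $H^2$-bounds.

We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$ and $\mathbb P$ for the Leray projection. We use the $L^r$-boundedness of $\mathbb P$ and $\nabla^2\Delta^{-1}$ for $1<r<\infty$. In particular, divergence-free fields satisfy Korn's inequality $\|\nabla y\|_r\le C_r\|e(y)\|_r$.

We impose the following assumptions, with some positive constants $\chi,\delta,K$:

$$
\phi_0,\phi_1\in C^\infty({\rm GL}^+(3))\ \text{ are frame indifferent},\qquad\phi_0\ge0\ \text{ on }{\rm SL}(3),\tag{3.1a}
$$

$$
c,\nu\in C^\infty(0,\infty)\ \text{ are positive},\qquad U(1)<\infty=U(\infty),\qquad\kappa=\chi c,\tag{3.1b}
$$

$$
\nu\ge\delta s,\qquad-1+2\delta\le\mu\le1,\qquad s^2|\nu_{ss}|\le K\nu,\tag{3.1c}
$$

$$
\text{either }\ \phi_1=0,\quad\text{or }\ \nu\ge\delta\ \text{ and }\ \sqrt{2U}\le Kc,\tag{3.1d}
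$$

$$
|T_i(F)|\le K,\quad|T_i'(F)[LF]|\le K|L|\qquad\text{for }F\in{\rm SL}(3),\ {\rm tr}L=0,\ i=0,1,\tag{3.1e}
$$

$$
g\in C^\infty([0,\infty)\times\Omega),\quad v_0,F_0,\theta_0\in C^\infty(\Omega),\quad{\rm div}\,v_0=0,\quad\det F_0=1,\quad\theta_0>0.\tag{3.1f}
$$

**Definition 3.1** (Smooth solutions). A smooth solution on $[0,t_*)$ is a quadruple $(v,F,\theta,\pi)\in C^\infty([0,t_*)\times\Omega)$ with $\theta>0$, $\det F=1$ and $\int\pi=0$ that satisfies (2.2) and $(v,F,\theta)|_{t=0}=(v_0,F_0,\theta_0)$.

**Theorem 3.2** (Global existence, uniqueness and regularity).

(i) *Under (3.1), the system (2.2) has exactly one smooth solution on $[0,\infty)$. It satisfies the balances (2.3) and (2.4).*

(ii) *If moreover $\phi_1=0$ and $g=0$, then*

$$
\|\nabla v(t)\|_2^2+\|\nabla s(t)\|_2^2\le C\Big(1+\frac1t\Big)\qquad\text{for all }t>0,
$$

*where $C$ depends on the initial data only through the total energy and $\min\theta_0$.*

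(iii) *If (3.1e) is omitted, there is a unique maximal smooth solution, defined on some interval $[0,t_*)$. If $t_*<\infty$, then $F$ is unbounded on $[0,t_*)\times\Omega$.*

Taking $\phi_0=\phi_1=0$ and $c$ constant gives the following special case. There $\nu$ is affine in $s$, so (3.1c) is immediate.

**Corollary 3.3** (Navier–Stokes–Fourier system). *Let $c,\kappa,\nu_1>0$ and $\nu_0\ge0$ be constants, and let $\nu(\theta)=\nu_0+\nu_1\sqrt\theta$. For every smooth force and all smooth data with ${\rm div}\,v_0=0$ and $\theta_0>0$, the system*

$$
\dot v+\nabla\pi={\rm div}\big(\nu(\theta)e(v)\big)+g,\qquad{\rm div}\,v=0,\qquad c\,\dot\theta=\kappa\Delta\theta+\nu(\theta)|e(v)|^2
$$

*on the three-dimensional torus has a unique smooth solution for all time.*

**Proof of Theorem 3.2.** The proof has seven steps.

*Step 1: Local solutions, uniqueness and continuation.* This step is the standard energy method for quasilinear systems [23], in the unknowns $(v,F,U)$. We use the Moser inequalities

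$$
\|\partial^\beta f\,\partial^{\beta'}\tilde f\|_2\le C\big(\|f\|_\infty\|\tilde f\|_{H^l}+\|\tilde f\|_\infty\|f\|_{H^l}\big),\qquad\|\Psi(f)\|_{H^l}\le C(1+\|f\|_{H^l}).
$$

Here $|\beta|+|\beta'|\le l$, and the second constant depends on the smooth function $\Psi$ and on a compact set containing the range of $f$.

Let $k\ge3$ and put

$$
N_k=1+\|(v,F,U)\|_{H^k}^2,\qquad\omega=1+\|\nabla v\|_\infty+\|\nabla U\|_\infty.
$$

Suppose that $(F,U)$ takes values in a compact set $\mathcal K\subset{\rm GL}^+(3)\times(0,\infty)$. For $|\alpha|\le k$, the Moser inequalities give

$$
\begin{aligned}
\|[\partial^\alpha,v\cdot\nabla](v,F,U)\|_2+\|(\nabla v)F\|_{H^k}+\|h\|_{H^k}&\le C\omega\big(\|\nabla v\|_{H^k}+\omega N_k^{1/2}\big),\\
\|[\partial^\alpha,\nu]e\|_2+\|T\|_{H^k}&\le C\omega N_k^{1/2}.
\end{aligned}
$$

Apply $\partial^\alpha$ to the three evolution equations and test by $\partial^\alpha(v,F,U)$. By Korn's and Young's inequalities, on bounded time intervals,

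$$
\frac{dN_k}{dt}+\varepsilon_{\mathcal K}\|\nabla v\|_{H^k}^2\le C_{k,\mathcal K}\,\omega^2N_k\tag{3.2}
$$

with some $\varepsilon_{\mathcal K}>0$.

To construct a solution, cut off the constitutive functions outside a neighbourhood of the range of the initial data, keeping $\nu$ bounded away from zero. Estimate (3.2) then holds for the Fourier–Galerkin approximations as long as they stay bounded. Since $H^3\subset W^{1,\infty}$, the case $k=3$ gives a common existence time. On that interval (3.2) bounds every $N_k$, and compactness gives a smooth limit. The cut-off is inactive for a time that depends only on $\mathcal K$, $N_3(0)$ and $g$. Equation (2.2b) preserves $\det F=1$.

If $d=(\tilde v,\tilde F,\tilde U)$ is the difference of two smooth solutions, then on compact time intervals

$$
\frac d{dt}\|d\|_2^2+\varepsilon\|\nabla\tilde v\|_2^2\le C\|d\|_2\big(\|d\|_2+\|\nabla\tilde v\|_2\big)
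$$

with some $\varepsilon>0$. Uniqueness follows from Gronwall's inequality.

There is thus a unique maximal smooth solution on an interval $[0,t_*)$, and it satisfies (2.3) and (2.4). Let $I=[0,\tau)$, where $\tau\le t_*$ is finite. By (3.2), to prove $t_*=\infty$ it suffices to show that

$$
F,\ U,\ 1/U\in L^\infty(I\times\Omega),\qquad\nabla v,\ \nabla U\in L^2(I;L^\infty).\tag{3.3}
$$

Below, (3.1e) is used only at the values taken by $F$. It holds automatically on bounded subsets of ${\rm SL}(3)$, so the proof of (3.3) will give both (i) and (iii).

*Step 2: First a-priori estimates.* If $\phi_1=0$, then $h\ge0$ and $B=0$. Otherwise (3.1d) gives $\theta_s=s/c\le K$. Hence $\theta\le Ks$ and

$$
h\ge-\frac{\theta^2|T_1|^2}{4\nu}\ge-CU.
$$

In both cases, the minimum principle in (2.5) yields $U(t)\ge\exp(-Ct)\min U(\theta_0)$, with $C=0$ in the first case. Together with (2.3), this gives on $I$

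$$
\|v\|_2+\|s\|_2\le C_0,\qquad s\ge\underline s>0.\tag{3.4}
$$

Up to and including (3.20), all constants depend only on $\Omega$, the material, $\sup_{I\times\Omega}|g|$, $C_0$ and $\underline s$.

Since $\mu\le1$, the ratio $\nu/s$ is nonincreasing. Along the solution, (3.1c) therefore gives

$$
\delta s\le\nu\le Cs,\qquad|\nu_s|\le C,\qquad|\nu_{ss}|\le C/s,\qquad Q(X_1,X_2)\ge\delta|X_1|^2.\tag{3.5}
$$

Put $A=T/\nu=T_0/\nu+(s/\nu)B$. Let $\partial$ be a spatial derivative or the convective derivative. The matrix $(\partial F)F^{-1}$ is traceless, so (3.1d), (3.1e) and (3.5) imply

$$
|A|+|B|\le C,\qquad|\partial A|+|\partial B|\le C\Big(|(\partial F)F^{-1}|+\frac{|\partial s|}s\Big).\tag{3.6}
$$

For the convective derivative, recall that $\dot FF^{-1}=\nabla v$.

*Step 3: Removing the elastic stress.* No bound on $\nabla F$ is available yet. We therefore subtract the part of the velocity that is driven directly by $T$. At each time, let $(w,q)$ be the mean-free solution of the Stokes system

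$$
{\rm div}\,\Sigma=0,\qquad{\rm div}\,w=0,\qquad\text{where }\ \Sigma=e(w)+A-q\mathbb I.\tag{3.7}
$$

Both $\nabla w$ and $q$ arise from $A$ by Fourier multipliers of order zero. Hence

$$
\|w\|_{W^{1,r}}+\|\Sigma\|_r\le C_r\qquad\text{for every }r<\infty.\tag{3.8}
$$

Set $u=v-w$ and $E=e(u)$. Then $\sigma=\nu E+\nu\Sigma-\tilde\pi\mathbb I$ with $\tilde\pi=\pi-\nu q$, and the equations become

$$
\dot v={\rm div}(\nu E)-\nabla\tilde\pi+f_1,\qquad\dot s=\chi\Big(\Delta s+\frac{|\nabla s|^2}s\Big)+\frac\nu s|E|^2+f_2,\tag{3.9}
$$

where

$$
f_1=\Sigma\nabla\nu+g,\qquad f_2=\frac\nu s\big(2E+e(w)\big){:}e(w)+B{:}e.
$$

We measure errors against the quantity

$$
D=1+\int\Big(s|\nabla E|^2+|\nabla^2s|^2+\frac{|\nabla s|^4}{s^2}\Big).
$$

By (3.4), (3.8) and $\Delta u=2\,{\rm div}E$, we have $\|(u,s)\|_2\le C$ and $\|(u,s)\|_{H^2}\le CD^{1/2}$. The Gagliardo–Nirenberg inequalities and (3.8) then give

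$$
\begin{gathered}
\|\nabla(u,v,s)\|_2\le CD^{1/4},\qquad\|\nabla(u,v,s)\|_6\le CD^{1/2},\\
\|\nabla(u,v,s)\|_3+\|s\|_\infty+\|f_1\|_2+\|f_2\|_2\le CD^{3/8}.
\end{gathered}\tag{3.10}
$$

We also need to estimate $\dot w$. Differentiating (3.7) by means of (2.1) gives another Stokes system:

$$
{\rm div}\Big(e(\dot w)-{\rm sym}(\nabla w\nabla v)+\dot A-\Sigma\nabla v^\top-\dot q\,\mathbb I\Big)=0,\qquad{\rm div}\,\dot w={\rm tr}(\nabla w\nabla v).
$$

Its $L^{3/2}$-estimate, together with (3.6), (3.8) for $r=6$, and (3.9), yields

$$
\|\nabla\dot w\|_{3/2}\le C\big(\|\nabla v\|_2+\|\dot s\|_{3/2}\big)\le C\big(D^{1/2}+\|E\|_3^2\big)\le CD^{3/4}.\tag{3.11}
$$

*Step 4: Enstrophy and Fisher information.* We first recall a known inequality for the dissipation of the Fisher information, cf. [4, 14]. Put $J=\nabla^2s-\nabla s\otimes\nabla s/s$. Integration by parts gives

$$
\int\frac{|\nabla s|^2}s\Delta s=\int\Big(\frac{|\nabla s|^4}{s^2}-\frac{2\,\nabla s\cdot(\nabla^2s)\nabla s}{s}\Big).
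$$

Consequently,

$$
\int\Big(\Delta s+\frac{|\nabla s|^2}s\Big)\Delta s=\|J\|_2^2,\qquad2\int\frac{|\nabla s|^4}{s^2}=-\int\frac{|\nabla s|^2\,{\rm tr}J+2\nabla s\cdot J\nabla s}s.
$$

The second identity and the Cauchy–Schwarz inequality show that $\||\nabla s|^2/s\|_2\le2\|J\|_2$. Hence also $\|\nabla^2s\|_2\le3\|J\|_2$.

Now test the two equations in (3.9) by $\Delta u$ and $\frac12\Delta s$. The pressure drops out. By (2.7) and (3.5), the viscous stress and the viscous heating together contribute

$$
\sum_k\int\Big(\partial_k(\nu E){:}\partial_kE-\frac12\partial_k\Big(\frac\nu s|E|^2\Big)\partial_ks\Big)\ge\delta^2\int s|\nabla E|^2.
$$

The terms with $f_1,f_2$ are at most $CD^{7/8}$ in absolute value. Thus, for some $\varepsilon_0>0$,

$$
2\varepsilon_0D\le C+\int\Big(\dot v\cdot\Delta u+\frac12\dot s\,\Delta s\Big).\tag{3.12}
$$

Since $\Delta u$ is divergence-free, a first consequence is

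$$
D\le C\big(1+\|\mathbb P\dot v\|_2^2+\|\dot s\|_2^2\big).\tag{3.13}
$$

Next, let $Y=\frac12\|\nabla u\|_2^2+\frac14\|\nabla s\|_2^2$. By (2.1) and $\dot u=\dot v-\dot w$,

$$
\frac{dY}{dt}+\int\Big(\dot v\cdot\Delta u+\frac12\dot s\,\Delta s\Big)=-\int\nabla u{:}\big(\nabla\dot w+\nabla u\nabla v\big)-\frac12\int\nabla s\cdot e\nabla s.
$$

By Korn's inequality, (3.8), (3.10) and (3.11), the first term on the right is at most $C(D^{7/8}+\|E\|_3^3)$. Since $e=E+e(w)$, the second is at most $\|sE\|_2D^{1/2}+CD^{3/4}$. With (3.12), this gives

$$
\frac{dY}{dt}+\varepsilon_0D\le C_1\Big(1+\int\big(|E|^3+s^2|E|^2\big)\Big).\tag{3.14}
$$

*Step 5: Viscous heating controls the cubic terms.* Let $M\ge1$ be a parameter. Until it is fixed, the constants do not depend on it. Define

$$
\Lambda=\big(|E|^2+M^2s^4\big)^{1/2},\qquad G(E,s)=s\Lambda,\qquad H=\int\Lambda|E|^2.
$$

Then

$$
\|E\|_3^3\le H,\qquad M\|sE\|_2^2\le H,\tag{3.15}
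$$

so the right-hand side of (3.14) is at most $C_1(1+2H)$.

The partial derivatives of $G$ are

$$
G_s=\Lambda+\frac{2M^2s^4}\Lambda\in[\Lambda,3\Lambda],\qquad S:=G_E=\frac{sE}\Lambda.
$$

We have $\Lambda\ge M^{1/2}s|E|^{1/2}$ and

$$
\partial_kS=\frac s\Lambda\Big(\partial_kE-\frac{E{:}\partial_kE}{\Lambda^2}E\Big)+\Big(1-\frac{2M^2s^4}{\Lambda^2}\Big)\frac E\Lambda\,\partial_ks.
$$

Therefore

$$
|S|\le M^{-1/2}|E|^{1/2},\qquad|\nabla S|\le\frac s\Lambda|\nabla E|+|\nabla s|.\tag{3.16}
$$

The first bound does not involve $s$. This is what allows us to estimate the pressure in unweighted spaces.

By (2.1) and the symmetry of $S$,

$$
\frac d{dt}\int G=\int G_s\dot s-\int S{:}\big(\nabla\dot w+\nabla u\nabla v\big)+\int S{:}\nabla\dot v.\tag{3.17}
$$

In the first integral, insert (3.9) and discard the nonnegative term containing $|\nabla s|^2/s$. Since $\|\Lambda\|_2\le\|E\|_2+M\|s\|_\infty\|s\|_2\le CMD^{3/8}$, we obtain

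$$
\int G_s\dot s\ge\delta H-3\|\Lambda\|_2\big(\chi\|\Delta s\|_2+\|f_2\|_2\big)\ge\delta H-CMD^{7/8}.
$$

By (3.16), $\|S\|_3\le\|E\|_{3/2}^{1/2}\le CD^{1/8}$. By (3.10) and (3.11), the second integral in (3.17) is therefore at most $CD^{7/8}$ in absolute value.

For the third integral, write ${\rm div}S=\mathbb P\,{\rm div}S+\nabla\Phi$, where $\Phi=\Delta^{-1}{\rm div}\,{\rm div}S$. Since $\|\Phi\|_r\le C_r\|S\|_r$, the bounds (3.10), (3.15) and (3.16) give

$$
\|\Phi\|_3+\|\Phi\|_4\le CD^{1/8},\qquad\|\Phi\|_6\le CM^{-1/2}H^{1/6}.\tag{3.18}
$$

Incompressibility implies

$$
{\rm div}\,\dot v={\rm tr}\big((\nabla v)^2\big),\qquad{\rm div}\,{\rm div}(\nu E)=\nabla^2\nu{:}E+2\nabla\nu\cdot{\rm div}E.
$$

Testing the first equation in (3.9) by $\mathbb P\,{\rm div}S$, we find $\int S{:}\nabla\dot v=-I_1-I_2-I_3+I_4$, where

$$
\begin{aligned}
I_1&=\int{\rm div}S\cdot{\rm div}(\nu E),& I_2&=\int\Phi\,\big(\nabla^2\nu{:}E+2\nabla\nu\cdot{\rm div}E\big),\\
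I_3&=\int f_1\cdot\mathbb P\,{\rm div}S,& I_4&=\int\Phi\,{\rm tr}\big((\nabla v)^2\big).
\end{aligned}
$$

For $I_1$, use (3.5), (3.16), $s^2/\Lambda\le1/M$ and $|E|\le\Lambda$:

$$
\begin{aligned}
|I_1|&\le C\int\Big(\frac1M|\nabla E|^2+s|\nabla E||\nabla s|+|E||\nabla s|^2\Big)\\
&\le C\Big(\frac DM+D^{1/2}\|s\|_\infty^{1/2}\|\nabla s\|_2+D^{1/2}\|sE\|_2\Big)\\
&\le C\big(M^{-1}D+D^{15/16}+M^{-1/2}(DH)^{1/2}\big).
\end{aligned}
$$

By (3.5), $|\nabla^2\nu|\le C(|\nabla^2s|+|\nabla s|^2/s)$, so $\|\nabla^2\nu\|_2\le CD^{1/2}$. With (3.18), this gives

$$
\begin{aligned}
|I_2|&\le\|\Phi\|_6\|\nabla^2\nu\|_2\|E\|_3+C\|\Phi\|_4\|s^{-1/2}\nabla s\|_4\|s^{1/2}\nabla E\|_2\\
&\le C\big(M^{-1/2}(DH)^{1/2}+D^{7/8}\big).
\end{aligned}
$$

Finally, $s/\Lambda\le1/\underline s$, so $\|\nabla S\|_2\le CD^{1/2}$ and

$$
|I_3|+|I_4|\le C\|\nabla S\|_2\|f_1\|_2+\|\Phi\|_3\|\nabla v\|_3^2\le CD^{7/8}.
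$$

Altogether, with $C_2$ independent of $M$,

$$
\frac d{dt}\int G\ge\delta H-C_2M^{-1/2}(D+H)-C_2MD^{15/16}.\tag{3.19}
$$

Put $\lambda=3C_1/\delta$, and fix $M$ so large that $\lambda C_2M^{-1/2}\le\min(C_1,\varepsilon_0/2)$. Subtract $\lambda$ times (3.19) from (3.14). The terms containing $H$ then have a nonpositive sum, and Young's inequality absorbs $D^{15/16}$. Hence

$$
\frac{d\mathcal Y}{dt}+\frac{\varepsilon_0}4D\le C,\qquad\text{where }\ \mathcal Y=Y-\lambda\int G+C_3.\tag{3.20}
$$

The subtracted functional is of lower order. Indeed, by (3.4) and $\|s\|_3^3\le\|s\|_2^{3/2}\|s\|_6^{3/2}$,

$$
0\le\int G\le\|s\|_2\|E\|_2+M\|s\|_3^3\le C(1+Y)^{3/4}.
$$

We can therefore choose $C_3$ so that

$$
\tfrac12(1+Y)\le\mathcal Y\le C(1+Y)\le CD^{1/2}.
$$

In particular, $\mathcal Y'+\varepsilon\mathcal Y^2\le C$ for some $\varepsilon>0$, and so $\mathcal Y(t)\le C(1+1/t)$. These constants have the same dependence as those in (3.20). If $\phi_1=0$ and $g=0$, then $C_0$ and $\underline s$ depend only on the initial energy and $\min\theta_0$, and not on $\tau$. In view of (3.8), this proves (ii) once (i) is known.

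From now on, constants may depend on all the data and on $\tau$. Integrating (3.20) gives

$$
\sup_I\big(\|v\|_{H^1}+\|s\|_{H^1}\big)+\int_ID\,dt\le C.\tag{3.21}
$$

*Step 6: Estimates of the convective derivatives.* Put

$$
a=\mathbb P\dot v,\qquad b=\dot v-a,\qquad\zeta=\frac{\dot s}s,\qquad Z=\frac12\|a\|_2^2+\frac14\|\dot s\|_2^2.
$$

The field $b=({\rm Id}-\mathbb P)\big((v\cdot\nabla)v\big)$ is a gradient, and ${\rm div}\,b={\rm tr}((\nabla v)^2)$. By (2.1),

$$
\dot e=e(a)+R,\qquad R=\nabla b-{\rm sym}\big((\nabla v)^2\big).
$$

Taking the divergence of (2.2a) gives $\Delta\pi={\rm div}\,{\rm div}(\nu e+T-v\otimes v)+{\rm div}\,g$. Since $|T|\le Cs$,

$$
\|\sigma\|_r\le C_r\big(1+\|s(1+|e|)\|_r+\|v\|_{2r}^2\big),\qquad1<r<\infty.\tag{3.22}
$$

From (3.10) and (3.21) we obtain

$$
\|v\|_6+\|s\|_6\le C,\qquad\|\sigma\|_3\le CD^{1/2},\qquad\|\nabla b\|_3+\|R\|_3\le CD.\tag{3.23}
$$

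By (2.1), $\ddot v={\rm div}(\dot\sigma-\sigma\nabla v^\top)+\dot g$. Testing by $a$ eliminates both $\dot\pi$ and $\partial_tb$, and gives

$$
\frac12\frac d{dt}\|a\|_2^2=\int\big(\sigma\nabla v^\top-\dot T-(\nu e)^{\boldsymbol\cdot}\big){:}\nabla a+\int\big(\dot g-(v\cdot\nabla)b\big)\cdot a.
$$

Similarly, the first equation in (2.5) gives $\ddot U=\chi\,{\rm div}(\nabla\dot U-2e\nabla U)+\dot h$. Moreover,

$$
\dot U=s^2\zeta,\qquad\dot s\,\ddot s=\zeta\ddot U-\zeta^2\dot U.
$$

Insert the equations for $\ddot U$ and $\dot U$ in the last identity and integrate by parts. The terms containing $\zeta\nabla\zeta\cdot\nabla U$ cancel, and we are left with

$$
\frac14\frac d{dt}\|\dot s\|_2^2+\frac\chi2\int s^2|\nabla\zeta|^2=\chi\int s\nabla\zeta\cdot e\nabla s+\frac12\int\dot s\,\Big(\frac\nu s|e|^2+B{:}e\Big)^{\boldsymbol\cdot}.
$$

We add the two balances, using

$$
(\nu e)^{\boldsymbol\cdot}=\nu\big(e(a)+R+\mu\zeta e\big),\qquad\frac{\dot s}2\Big(\frac\nu s|e|^2\Big)^{\boldsymbol\cdot}=\nu\zeta e{:}\big(e(a)+R\big)-\frac{1-\mu}2\nu\zeta^2|e|^2.
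$$

The form (2.6) appears for the second time:

$$
\begin{aligned}
\frac{dZ}{dt}&+\int\Big(\nu Q\big(e(a),\zeta e\big)+\frac\chi2s^2|\nabla\zeta|^2\Big)\\
&=\int\big(\sigma\nabla v^\top-\dot T-\nu R\big){:}\nabla a+\int\big(\dot g-(v\cdot\nabla)b\big)\cdot a\\
&\quad+\chi\int s\nabla\zeta\cdot e\nabla s+\int\dot s\,\Big(\frac\nu se{:}R+\frac12(B{:}e)^{\boldsymbol\cdot}\Big).
\end{aligned}\tag{3.24}
$$

By (3.6) and $T=\nu A$, we have $|\dot T|\le C(s|\nabla v|+|\dot s|)$ and $|\dot B|\le C(|\nabla v|+|\zeta|)$. Hölder's inequality, (3.10) and (3.23) now give

$$
\begin{aligned}
\|\sigma\nabla v^\top-\dot T-\nu R\|_2&\le C\big(D+\|\dot s\|_2\big),\\
\|\dot g-(v\cdot\nabla)b\|_2+\|e\nabla s\|_2&\le CD,\\
\|e{:}R\|_2&\le CD^{3/2},\\
\|(B{:}e)^{\boldsymbol\cdot}\|_2&\le C\big(\|\nabla a\|_2+D+D^{1/2}\|\zeta\|_3\big).
\end{aligned}
$$

Also, $\|\zeta\|_3\le C(\|\nabla\zeta\|_2+\|\dot s\|_2)$ by the Sobolev inequality and (3.4).

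By (3.5) and Korn's inequality, the dissipation in (3.24) controls $\|\nabla a\|_2^2+\|s\nabla\zeta\|_2^2$. Young's inequality, $D\ge1$ and (3.13) yield

$$
\frac{dZ}{dt}+\varepsilon\|\nabla a\|_2^2\le CD(D+Z)\le CD(1+Z).
$$

Since $D\in L^1(I)$ by (3.21), Gronwall's inequality bounds $Z$. Then (3.13) bounds $D$, and we conclude that

$$
u,s\in L^\infty(I;H^2),\qquad v\in L^\infty(I;W^{1,6}),\qquad a\in L^2(I;H^1).\tag{3.25}
$$

In particular, $v$ and $s$ are bounded, $b\in L^\infty(I;L^6)$, and $\dot v\in L^2(I;L^6)$.

*Step 7: Lipschitz bounds and conclusion.* Since $\sigma/\nu=E+\Sigma-(\tilde\pi/\nu)\mathbb I$,

$$
\frac12\Delta u=\mathbb P\,{\rm div}\frac\sigma\nu=\mathbb P\Big(\frac{\dot v-g}\nu-\frac{\sigma\nabla\nu}{\nu^2}\Big).
$$

By (3.22) and (3.25), both $\sigma$ and $\nabla\nu$ belong to $L^\infty(I;L^6)$. Hence $u\in L^2(I;W^{2,3})$. The Sobolev embedding, (3.8) and (3.22) then give $\nabla v,\sigma\in L^2(I;L^{12})$. A second use of the same identity shows that

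$$
u\in L^2(I;W^{2,4}).\tag{3.26}
$$

It remains to estimate $w$. Put $\Gamma_k=(\partial_kF)F^{-1}$, $\Gamma=(\Gamma_1,\Gamma_2,\Gamma_3)$ and $\mathcal X=3+\|\Gamma\|_4$. By (3.6), (3.7) and (3.25),

$$
\|\nabla^2w\|_4\le C\|\nabla A\|_4\le C\mathcal X.
$$

By Bernstein's inequality, the Littlewood–Paley block of $\nabla w$ at frequency $2^j$ is bounded in $L^\infty$ by $C\min(\|A\|_\infty,2^{-j/4}\|\nabla A\|_4)$. Summing over $j$ gives

$$
\|\nabla w\|_\infty\le C\ln\mathcal X.
$$

On the other hand, (2.2b) implies

$$
\dot\Gamma_k=\partial_k\nabla v+(\nabla v)\Gamma_k-\Gamma_k\nabla v-\sum_j(\partial_kv_j)\Gamma_j.
$$

Testing by $|\Gamma|^2\Gamma_k$ and summing over $k$, we get

$$
\frac{d\mathcal X}{dt}\le C\big(\|\nabla^2v\|_4+\|\nabla v\|_\infty\mathcal X\big)\le C\big(\|u\|_{W^{2,4}}+\ln\mathcal X\big)\mathcal X.
$$

By (3.26) and Gronwall's inequality for $\ln\mathcal X$, the function $\mathcal X$ is bounded on $I$. Thus $\nabla v\in L^2(I;L^\infty)$, and (2.2b) shows that $F$ is bounded.

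Finally, (3.25) and $\nabla v\in L^2(I;L^\infty)$ give

$$
\partial_tU-\chi\Delta U=h-v\cdot\nabla U\in L^2(I;L^6).
$$

The heat semigroup satisfies $\|\nabla\exp(\chi t\Delta)f\|_\infty\le Ct^{-3/4}\|f\|_6$. Duhamel's formula and Young's convolution inequality therefore yield $\nabla U\in L^2(I;L^\infty)$. The functions $U$ and $1/U$ are bounded by (3.25) and (3.4). This proves (3.3), and with it the theorem. ∎

**Remark 3.4** (*Deformations and boundary conditions*). If $F_0=\mathbb I$, the flow map $y(t,\cdot)$ of $v$ is a smooth volume-preserving diffeomorphism with $\nabla y=F\circ y$. The theorem thus also solves the Lagrangian problem, without interpenetration of matter.

Suppose next that the material is isotropic and that the smooth periodic data, including $g$, are symmetric under each coordinate reflection $\mathsf R$. For the unknowns this means

$$
v(\mathsf Rx)=\mathsf Rv(x),\qquad F(\mathsf Rx)=\mathsf RF(x)\mathsf R,\qquad\theta(\mathsf Rx)=\theta(x),
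$$

and $g$ transforms like $v$. By uniqueness, the symmetry persists. On the faces of the box with half the side lengths of $\Omega$, the normal velocity, the tangential traction and the heat flux then vanish. These are the boundary conditions of [21] for an insulated simple material.

**Remark 3.5** (*What is not covered*). The constants degenerate as $\delta\to0$, so the theorem does not decide the regularity problem for constant viscosity. Constant mass density and constant thermal diffusivity are used in the cancellations of Steps 4 and 6. Compressible materials and curved boundaries are not treated. For unbounded elastic stresses, we prove only the alternative in Theorem 3.2(iii).

## 4. Examples and remarks

To check (3.1c) in the examples, it is convenient to use $s^2\nu_{ss}/\nu=\mu^2-\mu+s\mu_s$.

**Example 4.1** (*Energy-controlled stresses*). Let $W\ge0$ be a smooth frame-indifferent energy, and put $T_W={\rm dev}(W'F^\top)$. Suppose that

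$$
|T_W(F)|+|T_W'(F)[LF]|\le C\big(1+W(F)\big)\qquad\text{for }F\in{\rm SL}(3),\ {\rm tr}L=0,\ |L|\le1.
$$

This is the stress control used in [1, 21], together with its analogue for the tangent moduli. It holds for the neo-Hookean and Mooney–Rivlin energies.

Let $\phi_0=f(W)$, where $f\ge0$ is smooth and $(1+W)|f'(W)|+(1+W)^2|f''(W)|$ is bounded. Then

$$
T_0=f'(W)T_W,\qquad T_0'[LF]=f'(W)T_W'[LF]+f''(W)(T_W{:}L)T_W,
$$

so (3.1e) holds. For example, the neo-Hookean energy $W=\frac12G_{\rm e}\big(|F|^2(\det F)^{-2/3}-3\big)$ and $f(W)=\beta\ln(1+W/\beta)$ with $\beta>0$ give a coercive energy on ${\rm SL}(3)$ with the stress

$$
T_0=\frac{G_{\rm e}\,{\rm dev}(FF^\top)}{1+G_{\rm e}(|F|^2-3)/(2\beta)}.
$$

Condition (3.1e) restricts only the behaviour at infinite strain. Hence any smooth nonnegative frame-indifferent energy, including a multi-well energy, can be kept unchanged on any prescribed bounded set of strains.

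**Example 4.2** (*The third law and entropic elasticity*). Let $\phi_1=0$ and $c=c_1\theta^\alpha$ with $\alpha>0$. As in [21], the entropy $c_1\theta^\alpha/\alpha$ vanishes at zero temperature. Assumptions (3.1b)–(3.1d) hold with

$$
\kappa=\chi c_1\theta^\alpha,\qquad\nu=\nu_0+\nu_1\theta^{(1+\alpha)/2},\qquad\nu_0\ge0,\ \nu_1>0.
$$

For $\alpha=1$ and $\nu_0>0$, the second alternative in (3.1d) holds too. One may then add an entropic energy $\theta\phi_1(F)$ with $\phi_1$ as in Example 4.1. This models heating under stretching, although the entropy at zero temperature then depends on the strain.

**Example 4.3** (*Viscosity laws of kinetic theory*). The law $\nu=\nu_1\sqrt\theta$ in Corollary 3.3 is that of hard spheres [6]. Sutherland's law

$$
\nu=\frac{\nu_1\theta^{3/2}}{\theta+\theta_{\rm S}}
$$

is also covered, for constant $c$ and $\kappa$ and for $\phi_1=0$, provided that $\min\theta_0>2\theta_{\rm S}$. For air this threshold is about $221$ K.

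To see this, use $\theta-2\theta_{\rm S}$ as the temperature variable, which leaves the form of (2.2) unchanged. Then $s^2=2c(\theta-2\theta_{\rm S})$ and

$$
\mu=1-\frac{6\theta_{\rm S}^2}{\theta(\theta+\theta_{\rm S})}\in[0,1].
$$

Moreover, $s\mu_s$ is bounded and $\nu\ge\frac23\nu_1\sqrt\theta$. Hence (3.1c) holds.

**Remark 4.4** (*Growth is needed only at extreme temperatures*). The viscosity of many solids and liquids does not increase under moderate heating, and (3.1c) allows for this. Choose any smooth function $\mu:(0,\infty)\to(-1,1]$ that vanishes near zero and equals one for large $s$. Then

$$
\nu(s)=\nu_0\exp\int_0^s\frac{\mu(r)}r\,dr,\qquad\nu_0>0,
$$

satisfies (3.1c). The viscosity may thus be constant, or moderately decreasing, up to an arbitrarily high temperature. Square-root growth beyond that temperature is enough for Theorem 3.2.
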